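# Puig's finiteness conjecture for principal blocks and blocks of maximal defect

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the blocks of finite groups with Sylow $p$-subgroups of bounded order have only finitely many source algebras. Thus Puig's finiteness conjecture holds for principal blocks, and for all blocks of maximal defect, for every prime and every defect group.

## 1. Introduction

Fix a prime $p$ and let $k=\overline{\mathbb F}_p$. A block $B$ of $kG$ with defect group $D$ has a *source algebra* $ikGi$, where $i$ is a primitive idempotent of $B^D$ with $\mathrm{Br}_D(i)\ne0$. Puig's finiteness conjecture [Th, §38] says that, for fixed $D$, only finitely many interior $D$-algebras arise in this way. Equivalently, blocks with defect group $D$ form finitely many splendid Morita equivalence classes.

**Known results.** The conjecture holds for cyclic $D$ (Linckelmann [Li]) and for the Klein four group (Craven–Eaton–Kessar–Linckelmann [CEKL]). It also holds within several families:

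- $p$-solvable groups and symmetric groups (Puig);
- alternating groups, double covers of symmetric and alternating groups, and Weyl groups (Kessar);
- families of unipotent blocks of classical groups (Hiss, Kessar).

For principal blocks it is known for particular $D$, notably in tame type (Koshitani, Lassueur, Sambale). In November 2026, Koshitani–Lassueur–Tuvay–Yılmaz [KLTY] proved it for blocks of maximal defect with dihedral $D$. Their introduction gives references for the results above.

For general $D$, finiteness results concern weaker equivalences. Bouc–Yılmaz [BY] treat functorial equivalence over a field of characteristic zero. Two recent preprints [OA] claim Donovan's conjecture, that is, finiteness up to Morita equivalence. The Morita class of a block does not determine its source algebra or the sources of its simple modules. We do not use [OA].

**New results.**

**Theorem A.** *For every $n$, the blocks of the finite groups $G$ with $|G|_p\le n$ have only finitely many source algebras, up to isomorphism of interior algebras. In particular, for every finite $p$-group $D$, Puig's conjecture holds for principal blocks, and for blocks of maximal defect, with defect group $D$.*

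By extension of scalars, the theorem holds over any algebraically closed field of characteristic $p$. It then holds over any complete discrete valuation ring with such a residue field, since a source algebra is determined by its reduction [Th, §38].

**Corollary B.** *Let $G$ range over the finite groups with $|G|_p\le n$.*

*(a) The indecomposable trivial source $kG$-modules have bounded composition length.*

*(b) The simple $kG$-modules have only finitely many vertex–source pairs, up to isomorphism. In particular, Feit's finiteness conjecture holds for simple modules of dimension prime to $p$.*

We do not prove Puig's conjecture for defect groups of unbounded index in a Sylow subgroup. Section 5 uses the classification of finite simple groups.

**Method.** Boltje and McHugh [BM] compute a Brauer quotient of a tensor product, with the action of the full normalizer, from the Brauer quotients of the factors. We apply their formula to two complexes attached to a $p$-subgroup $Q$ of a reductive group. One comes from a Deligne–Lusztig variety. The other comes from the derived subgroup of a Levi subgroup, regarded as a variety on which $Q$ has finitely many fixed points. The formula bounds the cohomology of all Brauer quotients of the product. It also shows that a prescribed trivial source module occurs in a single degree. Together these facts bound the length of that module.

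## 2. Complexes of $p$-permutation modules

Modules are finite-dimensional, and complexes have finitely many nonzero terms. A statement that a quantity is *bounded* means that it has an upper bound depending only on $p$ and on the bounds in the hypotheses.

Write $\operatorname{len}X$ for composition length, $P_S$ for the projective cover of a simple $kG$-module $S$, and $\Pi_G=\bigoplus_S P_S$. For a module or complex $C$ put
$$h(C)=h_G(C)=\max_S\sum_i[H^i(C):S].$$
Let $\lambda_v(G)$ be the largest length of an indecomposable $p$-permutation (that is, trivial source) module whose vertex has order at most $p^v$. Let $\lambda(G)=\max_v\lambda_v(G)$.

**Subgroups of bounded index.** If $N\le G$ has bounded index, then restriction and induction multiply $\operatorname{len}$ and $h$ by at most a bounded factor, and $h_G\le h_N\circ\mathrm{Res}$. This follows from Clifford's theorem applied to the normal core of $N$. Consequently $\lambda_v(N)/\lambda_v(G)$ and $\lambda_0(G)/\lambda_0(N)$ are bounded. We use these facts freely.

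**The Brauer construction.** For a $p$-subgroup $R$ put $\bar N(R)=N_G(R)/R$. We recall three facts from [Br], for a $p$-permutation module $X$.

- The map $M\mapsto M(R)$ is a bijection from the indecomposable $p$-permutation modules with vertex $R$ to the indecomposable projective $k\bar N(R)$-modules.
- The multiplicity of such an $M$ in $X$ equals that of $M(R)$ in $X(R)$.
- If $R\trianglelefteq R'$, then $X(R)(R'/R)$ is a restriction of $X(R')$.

If $|G|_p$ is bounded, each block has boundedly many simple modules, by the Brauer–Feit theorem. It also has boundedly many conjugacy classes of Brauer pairs. Hence it has boundedly many indecomposable $p$-permutation modules.

A complex is *minimal* if it has no nonzero contractible summand. Every complex $C$ is homotopy equivalent to a minimal summand $C^{\min}$.

**Lemma 2.1.** *Let $C$ be a minimal complex of $p$-permutation modules and $S$ a simple $k\bar N(R)$-module. The multiplicity of $P_S$ as a summand of $C^i(R)$ is at most*
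$$[H^i(C(R)):S]+[C^{i+1}(R):S].$$

*Proof.* Decompose the terms of $C$ into indecomposables. The summands $P_S$ in $C(R)$ all come from the module $M$ with $M(R)=P_S$. By minimality, the components $M\to M$ of the differential are nilpotent. So are the induced components $P_S\to P_S$. No other indecomposable module maps onto $P_S$. Thus, if $P_S$ has multiplicity $m$ in $C^i(R)$, the cokernel of $C^{i-1}(R)\to C^i(R)$ maps onto $S^m$. This cokernel is an extension of a submodule of $C^{i+1}(R)$ by $H^i(C(R))$. ∎

For the rest of this section, all groups have Sylow $p$-subgroups of bounded order. Call a complex $C$ of $p$-permutation modules **small** if it lies in a bounded range of degrees and $h(C(R))$ is bounded for all $p$-subgroups $R$, including $R=1$. Here $h$ may be computed over either $N_G(R)$ or $C_G(R)$.

**Lemma 2.2.** *Let $C$ be small and minimal, with all vertices of order at most $p^v$, where $v\ge1$. Suppose that $\lambda_{v-1}(\bar N(R))$ is bounded for all $R\neq1$. Then each non-projective indecomposable module has bounded multiplicity in each $C^i$.*

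*Proof.* It suffices to bound $h(C^i(R))$ for $R\ne1$. We use descending induction on $|R|$. Let $E$ be the component of $C(R)$ in one block of $\bar N(R)$.

A non-projective indecomposable summand $X$ of $E^i$ has a vertex $R'/R$ with $R<R'$ and $|R'|\le p^v$. Hence $\operatorname{len}X\le\lambda_{v-1}(\bar N(R))$. Its multiplicity equals that of $X(R'/R)$ in the restriction of $C^i(R')$ to $N_G(R)\cap N_G(R')$. This subgroup contains $C_G(R')$, so the multiplicity is bounded by induction. The block contains boundedly many such $X$.

Thus $E^i$ is the sum of a projective module and a module of bounded length. Since $\lambda_0(\bar N(R))$ is bounded, Lemma 2.1 bounds $\operatorname{len}E^i$ by descending induction on $i$. ∎

Let $\sigma(X)$ be the length of the projective-free part of $X$.

**Lemma 2.3.** *Suppose that $\lambda_0(G)$ is bounded. Let $C$ lie in a bounded range of degrees and have cohomology of bounded length. If $\sigma(C^i)$ is bounded for all $i\ne d$, then $\sigma(C^d)$ is bounded.*

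*Proof.* We have $\sigma(\Omega^{\pm1}X)\le\lambda_0(G)\sigma(X)$. A triangle $X\to Y\to Z\to$ in the stable category satisfies $\sigma(Y)\le\sigma(X)+\sigma(Z)$, because it comes from an extension of the projective-free parts of $Z$ and $X$. By rotation, if two terms of a short exact sequence have bounded $\sigma$, so does the third. Apply this to the sequences
$$0\to Z^i\to C^i\to B^{i+1}\to0,\qquad 0\to B^i\to Z^i\to H^i\to0,$$
working from both ends of $C$ towards degree $d$. ∎

Now let $\Gamma$ be a complex of $p$-permutation $(kG,kH)$-bimodules with twisted diagonal vertices, and let $C$ be a complex of $p$-permutation $kH$-modules. For a $p$-subgroup $R\le G$ and an injective homomorphism $\omega:R\to H$, put $\Delta_\omega=\{(x,\omega(x)):x\in R\}$. Let $N_\omega\le G$ be the first projection of $N_{G\times H}(\Delta_\omega)$.

The formula of Boltje and McHugh [BM, Theorem 6.4 and equation (1)] gives
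$$(\Gamma\otimes_{kH}C)(R)\cong\bigoplus_\omega \mathrm{Ind}_{N_\omega}^{N_G(R)}\Big(\Gamma(\Delta_\omega)\otimes_{kC_H(\omega R)}C(\omega R)\Big).\tag{1}$$
Here $\omega$ runs over representatives of the $N_G(R)\times H$-orbits. An element $g\in N_\omega$ acts as $(g,y)\otimes y$, for any $(g,y)$ normalizing $\Delta_\omega$. Their isomorphism is natural in both modules, so it applies to complexes.

Call $\Gamma$ **moderate** if it lies in a bounded range of degrees and
$$h_{C_G(R)}\big(\Gamma(\Delta_\omega)\otimes_{kC_H(\omega R)}\Pi_{C_H(\omega R)}\big)$$
is bounded for all $R$ and $\omega$.

**Lemma 2.4.** *Suppose that $\lambda_0(C_H(R'))$ is bounded for all $p$-subgroups $R'\le H$. If $\Gamma$ is moderate and $C$ is small, then $\Gamma\otimes_{kH}C$ is small.*

*Proof.* Formula (1) has boundedly many summands, and $C_G(R)\le N_\omega$. Fix $\omega$, and put $H_1=C_H(\omega R)$ and $A=\Gamma(\Delta_\omega)$. The terms of $A$ are projective over $kH_1$. By truncating $C(\omega R)$, it suffices to bound $h_{C_G(R)}(A\otimes_{kH_1}X)$ for a module $X$ with $h(X)$ bounded.

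Each block component of $X$ has bounded length. So, for bounded $j$, the term $P_j$ of its minimal projective resolution is a summand of boundedly many copies of $\Pi_{H_1}$. Now
$$[H^m(A\otimes X):S]\le\sum_{j\ge0}[H^{m+j}(A\otimes P_j):S].$$
Only those $m$ and $m+j$ in the range of degrees of $A$ matter, so the result follows from moderateness. ∎

## 3. Uniform bounds for Deligne–Lusztig complexes

Let $\mathbf G$ be a linear algebraic group over $\overline{\mathbb F}_r$, with $r\ne p$ and $\mathbf G^\circ$ reductive. Let $F$ be an endomorphism, some power of which is a Frobenius map. Call $(\mathbf G,F)$ **admissible** if

$(*)$ there is a power $q\ge\dim\mathbf G$ of $r$ such that $F^*$ sends every regular function to a $q$-th power.

Write $G=\mathbf G^F$, and similarly for $F$-stable subgroups. The **size** of the pair is $\max(\dim\mathbf G,\,|\mathbf G:\mathbf G^\circ|,\,|G|_p)$. In Sections 3 and 4, $(\mathbf G,F)$ is admissible of bounded size. No bound depends on $r$ or $q$.

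An automorphism $s$ of order $p$ of a connected reductive group $\mathbf H$ stabilizes a maximal torus $\mathbf T$ and a Borel subgroup containing it. The group $(\mathbf H^s)^\circ$ is reductive, with maximal torus $(\mathbf T^s)^\circ$, whose centralizer in $\mathbf H$ is $\mathbf T$ ([St, §§7–8], [DM, Theorem 1.8]). By the Frattini argument, $\mathbf H^s$ has at most $|W|p^{\dim\mathbf T}$ components, where $W$ is the Weyl group.

By iteration, the fixed points of a $p$-group of bounded order have reductive identity component and boundedly many components. Hence, for a $p$-subgroup $R\le G$, the groups $C_{\mathbf G}(R)$, $N_{\mathbf G}(R)$ and $N_{\mathbf G}(R)/R$ are admissible of bounded size. The group $\bar N(R)$ has index at most $|R|$ in $(N_{\mathbf G}(R)/R)^F$.

**Rickard complexes** ([Ri], [Ro]). To a quasi-projective variety $X$ with an action of a finite group one attaches a complex $\mathcal C(X)$ of $p$-permutation modules representing $R\Gamma_c(X,k)$. Its vertices lie in point stabilizers. Up to homotopy it commutes with restriction, induction and quotients by free actions, and
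$$\mathcal C(X)(R)\simeq\mathcal C(X^R).$$
We take $\mathcal C(X)$ minimal. By Lemma 2.1 and its dual, it then lies in degrees $[0,2\dim X]$.

For the rest of this section $\mathbf G$ is connected. For a unipotent radical $\mathbf U$ put
$$Y_{\mathbf U}=\{g\in\mathbf G:g^{-1}F(g)\in\mathbf U\}.$$
A *Borel pair* $(\mathbf T,\mathbf U)$ consists of an $F$-stable maximal torus and the unipotent radical of a Borel subgroup containing it. There are $|W|$ such pairs up to $G$-conjugacy. Put
$$\ell(\mathbf U)=\dim\mathbf U-\dim(\mathbf U\cap F\mathbf U),\qquad d(\mathbf U)=2\dim\mathbf U-\ell(\mathbf U).$$
Let $E_{\mathbf U}$ be the minimal complex of projective $kG$-modules representing $R\Gamma_c(Y_{\mathbf U},k)$. The **depth** $\delta(S)$ of a simple module is the least $\ell(\mathbf U)$ such that $P_S$ occurs in $E_{\mathbf U}$.

**Lemma 3.1** (Bonnafé–Rouquier). *Every simple module has a depth, and $\delta(S^*)=\delta(S)$. The complex $E_{\mathbf U}$ vanishes below degree $d(\mathbf U)$. If $P_S$ occurs above that degree, then $\delta(S)<\ell(\mathbf U)$.*

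*Proof.* The variety $Y_{\mathbf U}$ is an affine-space bundle over a Deligne–Lusztig variety $Y(\dot w)$ of dimension $\ell=\ell(\mathbf U)$. Degree $d(\mathbf U)$ corresponds to degree $\ell$ in $R\Gamma_c(Y(\dot w))$.

By [BR, §§8–9] (see also [Du, Theorem 3.10 and Corollary 3.11]), for each $S$ there is a $w$ with $R\mathrm{Hom}(R\Gamma_c(Y(\dot w)),S)\ne0$. For $w$ minimal with this property in the Bruhat order, the map $R\Gamma_c(Y(\dot w))\to R\Gamma(Y(\dot w))$ becomes an isomorphism under $R\mathrm{Hom}(-,S)$.

Condition $(*)$ makes the weight $F^*(2\rho)-w(2\rho)$ strictly dominant. So $Y(\dot w)$ is affine, by the criterion of [DL, 9.7]. Thus $R\Gamma_c$ lies in degrees $\ge\ell$ and $R\Gamma$ lies in degrees $\le\ell$. This proves the assertions about degrees. By Poincaré duality, for minimal $w$ the module $P_S^*=P_{S^*}$ also occurs in $R\Gamma_c$. Hence $\delta(S^*)\le\delta(S)$, and equality follows by symmetry. ∎

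**Lemma 3.2.** *For Borel pairs $(\mathbf T,\mathbf U)$ and $(\mathbf T',\mathbf U')$, the number $h_T\big(R\Gamma_c(G\backslash(Y_{\mathbf U}\times Y_{\mathbf U'}),k)\big)$ is bounded.*

*Proof.* We combine the stratification of [DL, §6] with Deodhar's decomposition. A *paving* is a filtration by closed subvarieties, and its pieces are the successive differences. A *tile* is a variety $\mathbb A^a\times\mathbb G_m^b$. The quantity $h_T(R\Gamma_c(-))$ is subadditive over $T$-stable pavings.

*Step 1: reduction to a Lang covering.* The map $(g,g')\mapsto(g^{-1}F(g),\,g'^{-1}F(g'),\,g^{-1}g')$ identifies the quotient with
$$\{(x,x',y)\in\mathbf U\times\mathbf U'\times\mathbf G: xF(y)=yx'\}.$$
An element $s\in T$ sends $(x,x',y)$ to $(sxs^{-1},x',sy)$. Pave this variety according to the Bruhat cell $F^{-1}(\mathbf U)\,\mathbf Tm\,F^{-1}(\mathbf U')$ containing $y$, where $m\mathbf T'm^{-1}=\mathbf T$.

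Fix $m$. Replacing $y$ by a triple $(u,t,u')$ with $y=utmu'$ gives an equivariant affine-space bundle, which only shifts cohomology. On its total space use the coordinates $t$ and
$$a_1=(t^{-1}xF(u)t)^{-1},\quad a_2=t^{-1}ut,\quad a_3=mu'm^{-1},\quad a_4=mx'F(u')^{-1}m^{-1}.$$
Each $a_i$ ranges over a maximal unipotent subgroup $\mathbf V_i$ normalized by $\mathbf T$. The group $T$ fixes the $a_i$ and translates $t$. The equation becomes
$$a_1a_2a_3a_4=t^{-1}F(t)\,m',\qquad m'=F(m)m^{-1}\in N_{\mathbf G}(\mathbf T).$$
Put $\mathbf B=\mathbf T\mathbf V_4$. Our variety is therefore the pullback of the Lang covering of $\mathbf T$ along a morphism $\tau:Z\to\mathbf T$, where
$$Z=\{(a_1,a_2,a_3): m'^{-1}a_1a_2a_3\in\mathbf B\}.$$

*Step 2: $Z$ is paved by boundedly many tiles.* The $\mathbf V_i$ are conjugate under $N_{\mathbf G}(\mathbf T)$. So it suffices to show the following, for $j\le3$ and $m_0,\dots,m_j\in N_{\mathbf G}(\mathbf T)$: the variety $\mathbf V_4^{\,j}$ is paved by boundedly many tiles, on each of which $m_0v_1m_1\cdots v_jm_j$ stays in one double coset of $\mathbf B$.

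We use induction on $j$. A reduced expression $s_1\cdots s_l$ for $m_j$ gives affine coordinates $c_1,c_2,\dots$ on $\mathbf V_4$ such that
$$v_jm_j\mathbf B=x_{\alpha_1}(c_1)\dot s_1\cdots x_{\alpha_l}(c_l)\dot s_l\,\mathbf B.$$
We may therefore add one factor $x_\alpha(c)\dot s$ at a time.

Let $f:Z'\to\mathbf B\dot w\mathbf B$ be a morphism from a tile. Write $f=b_1\dot wb_2$ with morphisms $b_i:Z'\to\mathbf B$. Then
$$f(z)x_\alpha(c)\dot s\in\mathbf B\,\dot w\,x_\alpha(c')\,\dot s\,\mathbf B,\qquad c'=e(z)c+e'(z),$$
where $e,e'$ are regular functions and $e$ is a unit. This double coset depends only on whether $c'=0$. So $Z'\times\mathbb A^1$ is paved by the two tiles $Z'$ and $Z'\times\mathbb G_m$, as required.

*Step 3: cohomology over a tile.* Units on a tile are scalar multiples of monomials. Hence $\tau$ is a translate of a homomorphism $\mathbb G_m^b\to\mathbf T$ there. By Lang's theorem, the pullback is $\mathbb A^a\times\mathbf A$, where $\mathbf A$ is a diagonalizable group containing $T$ with $\mathbf A/T\cong\mathbb G_m^b$. Its cohomology is the sum of $2^b$ copies of $k[T/(T\cap\mathbf A^\circ)]$. So $h_T\le2^b|T|_p$. ∎

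**Proposition 3.3.**

*(a) The numbers $\lambda_0(G)$, $h(E_{\mathbf U})$ and $h(E^i_{\mathbf U})$ are bounded, for all Borel pairs.*

*(b) Let $\mathbf{LU}$ be a parabolic subgroup with $F$-stable Levi complement $\mathbf L$. Then $h_G(R\Gamma_c(Y_{\mathbf U},k)\otimes_{kL}\Pi_L)$ is bounded.*

A bound for Cartan invariants in bounded rank is also obtained in [OA], by a different method. We need the bounds for the complexes as well.

*Proof.* (a) For a complex $X$ of projective modules put
$$t(X)=\max_{\mathbf U'}\dim H^*(X\otimes_{kG}E_{\mathbf U'}),$$
where $X$ is made a right module by inversion. Then $t(P_{S^*})=\max_{\mathbf U'}\sum_i[H^i(E_{\mathbf U'}):S]$. For $P$ projective put $\|P\|=(\dim\mathrm{End}\,P)^{1/2}$. This is the norm of its ordinary character, so $[P:S]\le\|P\|\,\|P_S\|$.

Decompose $E_{\mathbf U}$ according to the blocks of $G$ and the characters of $T_{p'}$. By Lemma 3.2 and the Künneth formula, each resulting minimal complex $E$ has $t(E)$ bounded.

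We show by induction on $j$ that $t(P_S)$ and $\|P_S\|$ are bounded when $\delta(S)=j$. Take $E$ as above with $\ell(\mathbf U)=j$, and put $d=d(\mathbf U)$. For $i>d$, a summand $P_S$ of $E^i$ has $\delta(S^*)=\delta(S)<j$. By Lemma 2.1 its multiplicity is at most
$$t(P_{S^*})+\|P_S\|\,\|E^{i+1}\|.$$
By descending induction on $i$, each $E^i$ with $i>d$ has boundedly many summands. So $\|E^i\|$ and $t(E^i)$ are bounded. Hence $t(E^d)\le t(E)+\sum_{i>d}t(E^i)$ is bounded.

Every $P_S$ with $\delta(S)=j$ is a summand of some such $E^d$. So $t(P_S)$ is bounded for all these $S$, and hence so is $t(P_{S^*})$. Since $E^{d-1}=0$, we have
$$\|P_S\|^2\le[E^d:S]\le t(P_{S^*})+\|P_S\|\,\|E^{d+1}\|.$$
This bounds $\|P_S\|$ and completes the induction.

Depths are at most $\dim\mathbf G$. So the Cartan invariants, $\lambda_0(G)$ and $h(E_{\mathbf U})$ are bounded. Lemma 2.1, applied block by block, then bounds $h(E_{\mathbf U}^i)$.

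(b) Put $\Phi=R\Gamma_c(Y_{\mathbf U},k)\otimes^{\mathbb L}_{kL}-$. Let $\Pi_j$ be the sum of the projective covers of the simple $kL$-modules of depth at most $j$, with $\Pi_{-1}=0$. We bound $h(\Phi\,\Pi_j)$ by induction on $j$.

Let $(\mathbf T,\mathbf V)$ be a Borel pair of $\mathbf L$ with $\ell(\mathbf V)=j$. Multiplication gives $Y_{\mathbf U}\times_LY_{\mathbf V}\cong Y_{\mathbf{UV}}$. So $\Phi E_{\mathbf V}\cong E_{\mathbf{UV}}$ has bounded $h$. By (a) and Lemma 3.1, each term of $E_{\mathbf V}$ outside degree $d(\mathbf V)$ is a summand of boundedly many copies of $\Pi_{j-1}$. Hence $h(\Phi E_{\mathbf V}^{d(\mathbf V)})$ is bounded. Finally, $\Pi_j$ is a summand of the sum of $\Pi_{j-1}$ and boundedly many modules $E_{\mathbf V}^{d(\mathbf V)}$. ∎

## 4. Trivial source modules of reductive groups

We again allow $\mathbf G$ to be disconnected.

**Theorem 4.1.** *For an admissible pair, $\lambda(G)$ is bounded in terms of the size.*

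Proposition 3.3 already bounds $\lambda_0$ for all admissible pairs of bounded size. For a $p$-subgroup $R\le G$ put $\mathbf C_R=C_{\mathbf G}(R)^\circ$.

Fix a $p$-subgroup $Q\le G$ of order $p^v$ and a Borel pair $(\mathbf S,\mathbf V)$ of $\mathbf C_Q$. Choose a cocharacter $\nu$ of $\mathbf S$ that is positive on the roots of $\mathbf V$ and nonzero on every nonzero weight of $\mathbf S$ in $\operatorname{Lie}\mathbf G$. Put
$$\mathbf L=C_{\mathbf G^\circ}(\nu)=C_{\mathbf G^\circ}(\mathbf S),\qquad \mathbf U=\{g\in\mathbf G^\circ:\lim_{z\to0}\nu(z)g\nu(z)^{-1}=1\},$$
$$\mathbf K=[\mathbf L,\mathbf L],\qquad\mathbf H=\mathbf LQ,\qquad H=\mathbf H^F.$$
The $F$-stable group $\mathbf H$ centralizes $\mathbf S$, so it normalizes $\mathbf U$ and $F\mathbf U$. We have $C_{\mathbf U}(Q)=\mathbf V$ and $C_{\mathbf L}(Q)^\circ=\mathbf S$. Since $\mathbf S$ is central in $\mathbf L$, **the group $C_{\mathbf K}(Q)$ is finite**.

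Define
$$Y=\{g\in\mathbf G:g^{-1}F(g)\in\mathbf U\},\qquad Y'=\mathbf KH=\{g\in\mathbf H:g^{-1}F(g)\in\mathbf K\}.$$
By left and right multiplication, $Y$ is a $(G,H)$-variety and $Y'$ is an $(H,Q)$-variety. All four actions are free, so both Rickard complexes have twisted diagonal vertices. Put
$$C'=\mathcal C(Y')\otimes_{kQ}k\simeq\mathcal C(Y'/Q),\qquad C=\mathcal C(Y)\otimes_{kH}C'.$$

**Lemma 4.2.** *The complex $C$ is small.*

*Proof.* By two applications of Lemma 2.4, it suffices to show that $\mathcal C(Y')$ and $\mathcal C(Y)$ are moderate.

*The variety $Y'$.* Let $R\le H$ and $\omega:R\to Q$. The set $Y'^{\Delta_\omega}$ is empty or a coset $\mathbf Ag$ of $\mathbf A=C_{Y'}(R)$. The module $\Pi_{C_Q(\omega R)}$ is the regular module. So we must bound $h_{C_H(R)}(R\Gamma_c(\mathbf A))$.

We have $\mathbf A^\circ=C_{\mathbf K}(R)^\circ$, and the Lang map sends $\mathbf A$ into $C_{\mathbf K}(R)$. By Lang's theorem, two elements whose images lie in the same component belong to the same coset of $C_H(R)\mathbf A^\circ$. Hence $C_H(R)$ has boundedly many orbits on the components of $\mathbf A$.

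The stabilizer of a component is $(\mathbf A^\circ)^F$. It acts trivially on the cohomology of that component, because $\mathbf A^\circ$ is connected. This cohomology has bounded dimension, by the Bruhat decomposition. Thus $H_c^*(\mathbf A)$ is a sum of boundedly many copies of the regular module of $C_H(R)/(\mathbf A^\circ)^F$.

This quotient has bounded $p$-part. It also has an abelian subgroup of bounded index, namely the image of $(C_{\mathbf L}(R)^\circ)^F$. So its regular module has bounded $h$.

*The variety $Y$* (compare [BDR, §3]). Let $R\le G$, let $\omega:R\to H$, and put $R'=\omega R$. The cocharacter $\nu$ takes values in $\mathbf C_{R'}$. So $C_{\mathbf U}(R')$ is the unipotent radical of a parabolic subgroup of $\mathbf C_{R'}$, with $F$-stable Levi complement $C_{\mathbf L}(R')^\circ$.

If $g\in Y^{\Delta_\omega}$, then $g^{-1}xg=\omega(x)$ for all $x\in R$. Applying $F$ shows that $g^{-1}F(g)\in C_{\mathbf U}(R')$. Lang's theorem in $\mathbf C_{R'}$ gives
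$$g\in G\cdot Y_{C_{\mathbf U}(R')},\tag{2}$$
where the last variety is formed inside $\mathbf C_{R'}$.

So the fixed set is empty unless $\omega$ is induced by an element of $G$. In that case we may assume that $R=R'$ and that $\omega$ is the inclusion. Then
$$Y^{\Delta_\omega}=C_G(R)\times_{\mathbf C_R^F}Y_{C_{\mathbf U}(R)}.$$
The module $\Pi_{C_H(R)}$ is a summand of the module induced from $\Pi_{(C_{\mathbf L}(R)^\circ)^F}$. Proposition 3.3(b), applied to $\mathbf C_R$, now gives the required bound. ∎

Let $M$ be an indecomposable $p$-permutation $kG$-module with vertex $R$, and write $M(R)=P_S$. The restriction of $S$ to the normal subgroup $\mathbf C_R^F$ of $N_G(R)$ is semisimple. Define $\delta(M)$ to be the least depth of a constituent.

**Lemma 4.3.** *All vertices of summands of $C$ have order at most $p^v$. Moreover:*

*(a) If $M$ has a vertex of order $p^v$ and occurs in $C^{\min}$ outside degree $d(\mathbf V)$, then $\delta(M)<\ell(\mathbf V)$.*

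*(b) Let $M$ have vertex $Q$, with $M(Q)=P_S$. Suppose that $P_{S_0}$ occurs in $E_{\mathbf V}^{d(\mathbf V)}$ for some constituent $S_0$ of the restriction of $S$ to $\mathbf C_Q^F$. Then $M$ occurs in $C^{\min}$ in degree $d(\mathbf V)$.*

*Proof.* Applying (1) twice gives $C(R)=0$ for $|R|>p^v$.

The stabilizer in $H$ of a point $gQ\in Y'/Q$ is $H\cap gQg^{-1}$. Let $X_0$ be the set of points whose stabilizer has order $p^v$. For such a stabilizer $Q_1=gQg^{-1}$, the set $(Y'/Q)^{Q_1}=gN_{Y'}(Q)/Q$ is finite, because $C_{\mathbf K}(Q)$ is finite. So $X_0$ is a finite $H$-set. For every $R'\le H$ of order $p^v$ we have
$$C'(R')\simeq(kX_0)(R')$$
as complexes of $kN_H(R')$-modules.

Let $R\le G$ have order $p^v$. The right side of (1) involves $C'$ only through these Brauer quotients. Therefore
$$C(R)\simeq(\mathcal C(Y)\otimes_{kH}kX_0)(R)\simeq\bigoplus_{Q_1}\mathcal C\big((Y/Q_1)^R\big).\tag{3}$$
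Here $Q_1$ runs over the stabilizers of representatives of the $H$-orbits on $X_0$. We may take $Q$ to be one of them.

Put $\mathbf V_1=C_{\mathbf U}(Q_1)$ and $G_1=\mathbf C_{Q_1}^F$. A point $gQ_1$ is fixed by $R$ exactly when $g^{-1}Rg=Q_1$. By (2), there is no such point unless $R$ is $G$-conjugate to $Q_1$, and
$$(Y/Q_1)^{Q_1}=\bar N(Q_1)\times_{G_1}Y_{\mathbf V_1}.$$
The complex of this variety is $k\bar N(Q_1)\otimes_{kG_1}E_{\mathbf V_1}$, up to homotopy. Apply $\mathrm{Hom}(-,S)$ and use adjunction. We find that $P_S$ occurs in degree $i$ of its minimal form exactly when $P_{S_0}$ occurs in $E^i_{\mathbf V_1}$ for some constituent $S_0$ of $\mathrm{Res}_{G_1}S$.

The group $Q_1$ is $\mathbf H$-conjugate to $Q$, and $\mathbf H$ centralizes $\mathbf S$ and normalizes $\mathbf U$ and $F\mathbf U$. So $(\mathbf S,\mathbf V_1)$ is a Borel pair of $\mathbf C_{Q_1}$. Since $\mathbf V_1\cap F\mathbf V_1=C_{\mathbf U\cap F\mathbf U}(Q_1)$, we also get
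$$\ell(\mathbf V_1)=\ell(\mathbf V),\qquad d(\mathbf V_1)=d(\mathbf V).$$

Finally, $C^{\min}(R)$ is a complex of projective $k\bar N(R)$-modules, and it is minimal by the proof of Lemma 2.1. A module $M$ with vertex $R$ occurs in $C^{\min}$ in the same degrees as $M(R)$ occurs in $C^{\min}(R)$. Both assertions now follow from (3) and Lemma 3.1. ∎

*Proof of Theorem 4.1.* We prove by induction on $v$ that $\lambda_v$ is bounded in terms of the size, for all admissible pairs. The case $v=0$ is known. Let $v\ge1$. By induction, $\lambda_{v-1}(G)$ and all $\lambda_{v-1}(\bar N(R))$ are bounded.

We bound the lengths of the modules $M$ with vertices of order $p^v$ by a second induction, on $\delta(M)\le\dim\mathbf G$. Let $Q$ be a vertex of $M$, and let $S_0$ be a constituent that realizes $\delta(M)$. Choose a Borel pair $(\mathbf S,\mathbf V)$ of $\mathbf C_Q$ with $\ell(\mathbf V)=\delta(M)$ such that $P_{S_0}$ occurs in $E_{\mathbf V}$. By Lemma 3.1 it occurs in degree $d=d(\mathbf V)$.

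Form $C$ as above, and let $E$ be the component of $C^{\min}$ in the block of $M$. By Lemma 4.2, the cohomology of $E$ has bounded length. By Lemma 2.2, each $E^i$ has boundedly many non-projective indecomposable summands. For $i\ne d$, Lemma 4.3(a) shows that each of them has either a smaller vertex than $M$, or a vertex of the same order and smaller depth. So $\sigma(E^i)$ is bounded for $i\ne d$.

Lemma 2.3 bounds $\sigma(E^d)$. By Lemma 4.3(b), the non-projective module $M$ is a summand of $E^d$. Hence $\operatorname{len}M$ is bounded. ∎

## 5. Arbitrary finite groups

Let a $p$-group $P$ act on a finite group $A$. Let $\mu(A,P)$ be the least $m$ such that $1\in kA$ is a sum of orthogonal $P$-fixed idempotents $i$ with $\operatorname{len}(kAi)\le m$. Passing to a subgroup of $P$ does not increase $\mu$.

We use the following observation.

(†) Suppose that $P$ permutes a set of orthogonal idempotents $e$ with sum $1$. If each $e$ is a sum of orthogonal idempotents $i$, fixed by the stabilizer $P_e$, with $\operatorname{len}(kAi)\le m$, then $\mu(A,P)\le|P|m$.

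Indeed, take the idempotents $\mathrm{Tr}_{P_e}^P(i)$, for one $e$ in each orbit.

**Lemma 5.1.**

*(a) If $N\trianglelefteq A$ is $P$-stable, then $\mu(A/N,P)\le\mu(A,P)\le|A:N|\,\mu(N,P)$.*

*(b) If $P$ permutes the factors of $A=\prod A_j$, with stabilizers $P_j$, then $\mu(A,P)\le|P|\prod\mu(A_j,P_j)$.*

*(c) If $A$ is a $p'$-group and $|P|$ is bounded, then $\mu(A,P)$ is bounded.*

*Proof.* For (a), map decompositions of $1$ along $kN\to kA$ and $kA\to k[A/N]$. For (b), choose a decomposition for one factor in each orbit and transport it by $P$. Then apply (†) to the tensor products of the idempotents.

For (c), by (†) it suffices to treat a $P$-stable block $\mathrm{End}_k(V)$ of $kA$. The module $V$ extends to a simple $k[A\rtimes P]$-module of dimension prime to $p$. Choose an indecomposable summand $V_0$ of $\mathrm{Res}_PV$ of dimension prime to $p$. It is a source of $V$.

Sources of simple modules of $p$-solvable groups are endo-permutation modules of finite order in the Dade group (Puig; see [Fe] and [BK, Proposition 4.4]). The Dade group is finitely generated [Pu]. So $\dim V_0$ is bounded.

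Now $\mathrm{Res}_PV$ is a summand of $V_0\otimes(V_0^*\otimes V)$. The module $V_0^*\otimes V$ is a permutation $kP$-module, being a summand of $kA$. So every indecomposable summand of $\mathrm{Res}_PV$ has dimension at most $|P|\dim V_0$. For the projection $i$ onto such a summand, $\operatorname{len}(kAi)=\dim iV$. ∎

The next lemma is an equivariant form of constructions of Fong and Dade.

**Lemma 5.2.** *Let $N\trianglelefteq A$, and let $b$ be an $A$-stable block idempotent of $kN$ such that $A$ acts on $kNb$ by inner automorphisms. Suppose that $N$ or $A/N$ is a $p'$-group, and that $P$ stabilizes $N$ and $b$.*

*Then there is a finite central extension $X$ of $A/N$ by a $p'$-group, with an action of $P$, such that $b$ is a sum of orthogonal $P$-fixed idempotents $i\in kA$ with*
$$\operatorname{len}(kAi)\le\mu(N,P)\,\mu(X,P).$$
*If $P$ acts on $A$ by inner automorphisms, then it acts on $X$ by inner automorphisms.*

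*Proof.* Let $U$ be the group of elements of $\bigcup_{a\in A}(kNb)^\times a$ that centralize $kNb$. It is a central extension of $A/N$ by $Z(kNb)^\times=k^\times\times(1+J)$, where $J$ is the radical of $Z(kNb)$. The abelian $p$-group $1+J$ has finite exponent.

If $N$ is a $p'$-group, then $J=0$. If $A/N$ is a $p'$-group, then $1+J$ has a unique complement in $U/k^\times$. In either case $U$ contains a $P$-stable central extension of $A/N$ by $k^\times$. This group is locally finite, so it has a finite $P$-stable subgroup $X$ mapping onto $A/N$.

Multiplication is a $P$-equivariant surjection of algebras $kNb\otimes kX\to kAb$. The images of tensor products of idempotents give the required decomposition of $b$. Finally, for $a\in A$ we can write $ab=ux$ with $u\in(kNb)^\times$ and $x\in X$. Then $a$ and $x$ induce the same automorphism of $X$. ∎

**Lemma 5.3.** *Let $N\trianglelefteq A$ be $P$-stable of index prime to $p$. If $|P|$, $|N|_p$ and $\mu(N,P)$ are bounded, then $\mu(A,P)$ is bounded.*

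*Proof.* Let $b$ be a block idempotent of $kN$, with stabilizers $A_b$ and $P_b$. Let $A[b]\trianglelefteq A_b$ consist of the elements acting on $kNb$ by inner automorphisms.

The bimodules $kNba$, for $a\in A_b$, are indecomposable $p$-permutation modules in one block of $N\times N$. Two of them are isomorphic exactly when the elements lie in the same coset of $A[b]$. Hence $|A_b:A[b]|$ is bounded.

By Lemmas 5.2 and 5.1(c), $b$ is a sum of orthogonal $P_b$-fixed idempotents $i$ with $\operatorname{len}(kA[b]\,i)$ bounded. Induction to $A_b$ multiplies length by a bounded factor. Induction from $A_b$ to $A$ preserves the length of modules lying over $b$, by the Fong–Reynolds theorem. Now apply (†). ∎

**Lemma 5.4.** *Let $L$ be quasisimple, with $|L|_p$ bounded and greater than $1$. Then $\mathrm{Out}(L)$ has a $p'$-subgroup of bounded index, and $\mu(L,P)$ is bounded for every $p$-subgroup $P\le\mathrm{Aut}(L)$.*

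*Proof.* We may discard groups of bounded order. By the classification, $L$ is then of Lie type in characteristic $r\ne p$. Its rank is bounded, by the order formulas and Fermat's little theorem. By Lemma 5.1(a), we may replace $L$ by its universal cover. Apart from finitely many groups, this is $\mathbf K^{F_1}$ with $\mathbf K$ simple and simply connected.

We use the description of automorphisms in [GLS, §2.5]. Let $\varphi$ be the exceptional isogeny for types $B_2$ and $F_4$ with $r=2$, and for $G_2$ with $r=3$. Otherwise let $\varphi$ be the standard $r$-power Frobenius map. Then $F_1=\tau\varphi^f$, where $\tau$ is a graph automorphism commuting with $\varphi$.

Let $A_0$ be the group of algebraic automorphisms of $\mathbf K$ commuting with $F_1$. Its image in $\mathrm{Aut}(L)$ is normal and contains $\mathrm{Inn}(L)$ with bounded index. The quotient by this image is cyclic of order $f$, generated by $\varphi$.

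Write $f=ef'$, where $e$ is the $p$-part of $f$. We have $x^e\equiv x\pmod p$, and $x\equiv1\pmod p$ implies $x^e\equiv1\pmod{pe}$. Since $p$ divides $|L|$, the order formulas show that $e$ is bounded. This proves the first assertion. Put $\psi=\varphi^{f'}$. The image of $\langle A_0,\psi\rangle$ is normal of $p'$-index in $\mathrm{Aut}(L)$, so it contains $P$.

We make these automorphisms algebraic by restriction of scalars. On $\mathbf K^e$ define
$$F(x_1,\dots,x_e)=(\tau\psi x_e,\psi x_1,\dots,\psi x_{e-1}).$$
The first projection identifies $(\mathbf K^e)^F$ with $L$. Let $\tilde A$ be the group of algebraic automorphisms of $\mathbf K^e$ commuting with $F$. It contains the $F$-fixed points of the adjoint group, a group of order $|L|$, with bounded index. So $|\tilde A|_p$ is bounded.

Each $\alpha\in A_0$ is induced by $(\alpha,\psi\alpha\psi^{-1},\dots,\psi^{e-1}\alpha\psi^{1-e})\in\tilde A$. The automorphism $\psi$ of $L$ is induced by
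$$(x_1,\dots,x_e)\mapsto(x_2,\dots,x_e,\tau^{-1}x_1),$$
which also lies in $\tilde A$. So some $p$-subgroup $\tilde P\le\tilde A$ maps onto $P$.

Put $\mathbf G=\mathbf K^e\rtimes\tilde P$, with $F$ acting trivially on $\tilde P$. This pair has bounded size. If $(*)$ fails, then $r^{f'}$ is bounded, and so is $|L|$. Otherwise Theorem 4.1 bounds $\lambda(L\rtimes\tilde P)$.

For a primitive idempotent $i$ of $(kL)^P$, the module $kLi$ is an indecomposable summand of the permutation $k[L\rtimes\tilde P]$-module $kL$. So its length over $kL$ is at most $|\tilde P|\,\lambda(L\rtimes\tilde P)$. ∎

**Lemma 5.5.** *Suppose that $|G|_p$ is bounded and $O_{p'}(G)\le Z(G)$. Let a Sylow $p$-subgroup $P$ act by conjugation. Then $\mu(G,P)$ is bounded.*

*Proof.* The components $L_1,\dots,L_t$ of $G$ have simple quotients of order divisible by $p$. So $t$ is bounded. The generalized Fitting subgroup $N=F^*(G)$ is a $P$-equivariant quotient of
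$$O_{p'}(G)\times O_p(G)\times L_1\times\dots\times L_t.$$
By Lemmas 5.1 and 5.4, $\mu(N,P)$ is bounded.

The subgroup $G_0$ that centralizes $O_p(G)$ and normalizes every $L_j$ has bounded index. The kernel of $G_0\to\prod\mathrm{Out}(L_j)$ lies in $NC_G(N)=N$. By Lemma 5.4, $G/N$ therefore has a $p'$-subgroup of bounded index. Its core is a normal $p'$-subgroup $A/N$ of bounded index. Apply Lemma 5.3 to $A$, and then Lemma 5.1(a). ∎

**Proposition 5.6.** *If $|G|_p$ is bounded, then the source algebras of all blocks of $kG$ have bounded dimension.*

*Proof.* Let the block $B$ cover the block idempotent $b$ of $N=O_{p'}(G)$. The Fong–Reynolds correspondence preserves source algebras and does not increase $|G|_p$. Applying it repeatedly, we may assume that $b$ is $G$-stable. Since $kNb$ is a matrix algebra, $G$ acts on it by inner automorphisms.

Apply Lemma 5.2 with $A=G$ and a Sylow $p$-subgroup $P$. As $O_{p'}(G/N)=1$, the subgroup $O_{p'}(X)$ is central in $X$. Also $P$ acts on $X$ by inner automorphisms. Lemmas 5.5 and 5.1(c) bound $\mu(X,P)$ and $\mu(N,P)$. So $b$ is a sum of orthogonal $P$-fixed idempotents $j$ with $\operatorname{len}(kGj)$ bounded.

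Choose a defect group $D\le P$ of $B$ and a source idempotent $i\in B^D$. By the Krull–Schmidt theorem for $k[G\times D]$, the module $kGi$ is isomorphic to a summand of some $kGj$. Hence
$$\dim ikGi=\dim\mathrm{End}_{kG}(kGi)\le(\operatorname{len}kGj)^2.\qquad∎$$

## 6. From bounded dimension to finiteness

The following statement is due to Puig and appears without proof in [Th, 38.6]. We prove it by Gabriel's rigidity argument.

**Lemma 6.1.** *There are only finitely many source algebras with a given defect group $D$ and a given dimension.*

*Proof.* Let $A=iBi$ be such a source algebra. It is a permutation $k[D\times D]$-module, and there are finitely many of these in each dimension. So we may fix the underlying bimodule $V$.

Let $\mathcal X$ be the affine scheme of associative multiplications in $\mathrm{Hom}_{D\times D}(V\otimes_{kD}V,V)$. The smooth group $\mathrm{Aut}_{D\times D}(V)$ acts on $\mathcal X$. Source algebras in the same orbit are isomorphic as interior $D$-algebras. We show that the orbit of $A$ is open.

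The identity of $B$ lies in $\mathrm{Tr}_D^G(B^DiB^D)$. So multiplication $Bi\otimes_{kD}iB\to B$ splits as a bimodule map. Multiplying by $i$ on both sides gives an element $\sum x_j\otimes y_j\in A\otimes_{kD}A$ that commutes with $A$ and satisfies $\sum x_jy_j=1$.

A tangent vector to $\mathcal X$ at $A$ is a $kD$-bimodule map $f:A\otimes_{kD}A\to A$ satisfying
$$yf(a,b)-f(ya,b)+f(y,ab)-f(y,a)b=0.$$
Put $g(a)=\sum x_jf(y_j,a)$. This is a $kD$-bimodule map, and
$$ag(b)-g(ab)+g(a)b=\sum x_j\big(f(y_ja,b)-f(y_j,ab)+f(y_j,a)b\big)=f(a,b).$$
So the differential of the orbit map is onto the tangent space. Hence $\mathcal X$ is smooth at $A$ and the orbit is open. A noetherian space contains no infinite family of disjoint nonempty open sets. ∎

*Proof of Theorem A.* There are finitely many $p$-groups of order at most $n$. Now combine Proposition 5.6 and Lemma 6.1. ∎

*Proof of Corollary B.* By the splitting in the proof of Lemma 6.1, every $B$-module $M$ is a summand of $kGi\otimes_{kD}iM$.

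(a) If $M$ is indecomposable with trivial source, then $iM$ is a permutation $kD$-module. So $M$ is a summand of $kGi\otimes_{kR}k$ for some $R\le D$. Hence $\operatorname{len}M\le\operatorname{len}kGi\le\dim ikGi$.

(b) If $M$ is simple, then $iM$ is a simple $ikGi$-module. It is also a summand of $\mathrm{Res}_DM$. So some indecomposable $kD$-summand of $iM$ shares a vertex and a source with $M$. By Theorem A there are finitely many possibilities for the $kD$-module $iM$. ∎
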